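\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\pt}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}

\title[The Weil-Petersson foliation]{The Weil-Petersson foliation for
hyperbolic Riemann surfaces with a cone point of angle $4\pi$}
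\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For hyperbolic surfaces with one cone point of angle $4\pi$, the null
foliation of the Weil-Petersson form is ergodic, and every leaf with
injective holonomy is dense in the moduli space. All other ergodic
invariant measures of finite degree live on algebraic leaves. In genus at
least four the algebraic leaves are exactly the Hurwitz curves.
\end{abstract}

\maketitle

\section{Introduction}

A conformal hyperbolic metric with cone angles $2\pi(1-a_j)$ exists, and is
unique, whenever the Gauss-Bonnet theorem allows it \cite{McO,Tr}.
Schumacher and Trapani \cite{ST} developed the Weil-Petersson geometry of
these metrics for weights $0<a_j\leq1$, and obtained K\"ahler forms on the
moduli spaces of pointed curves. Weil-Petersson forms can also be read off
from the holonomy, as pull-backs of Goldman's symplectic form
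\cite{Go1,Mo}. This description remains meaningful for negative weights.

At the weight $-1$ the picture changes. A cone point of angle $4\pi$ can be
moved without changing the holonomy \cite{Tan}, so the form on
$\cM_{g,1}$ acquires a kernel. The kernel is tangent to a foliation by
Riemann surfaces, which we call the Weil-Petersson foliation. It is also
known as the isomonodromic foliation. Its local geometry was studied by
Francaviglia and Ruffoni \cite{FR}, and the symplectic geometry in genus
two by Faraco and Maret \cite{FM}.

The flat counterpart is the isoperiodic foliation of abelian differentials.
Its ergodicity is due to McMullen \cite{McM} in genus two and three, and to
Calsamiglia, Deroin and Francaviglia \cite{CDF} and Hamenst\"adt
\cite{Ham} in general. There the transverse structure is linear, and
homogeneous dynamics is available. In the hyperbolic case the periods are
replaced by a character variety, on which Goldman \cite{Go3} conjectured
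the mapping class group to act ergodically. For this problem see March\'e
and Wolff \cite{MW} in genus two, Lin \cite{Lin} for Euler number zero, and
Wan \cite{Wan} for small Euler numbers. Our Euler number is $2g-3$.
Moreover, a leaf is only a connected component of a fiber of the holonomy
map, so the foliation is a finer object than that action. We use none of
these results.

Our purpose is to determine the global behavior of the leaves in every
genus $g\geq2$. We prove that the foliation is ergodic, that every leaf
with injective holonomy is dense, and that the Weil-Petersson volume is, up
to a factor, the only invariant measure carried by such leaves
(Theorem~\ref{th:erg}). We then classify the invariant measures of finite
degree, with no assumption on the holonomy: apart from the Weil-Petersson
volume, they are carried by algebraic leaves (Theorem~\ref{th:meas}). For
$g\geq4$ a leaf is algebraic if and only if its holonomy is discrete, in
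which case it is a Hurwitz curve (Theorem~\ref{th:alg}).

The proof begins with a minimum principle for Hodge norms, which forces the
Jacobians along every leaf to degenerate. It was suggested by Hass's use of
stable minimal surfaces in the simple loop problem \cite{Has}; Hodge norms
were applied to compact subvarieties of $\mathcal A_g$ in \cite{GMST}. We
then pinch a non-separating curve within the given leaf by moving the cone
point along twin segments, a surgery which is also basic in \cite{CDF}. The
passage from irrational rotations to twist flows follows \cite{GX,MW}. For
the classification of measures we use a variation of Hodge structure of
weight three on the normal bundle, and a semisimplicity argument modeled on
\cite{AEM,Fi}.

Some questions remain open here. We treat one cone point only. We do not
determine the closures of all leaves with non-injective holonomy, nor the
algebraic leaves for $g=2,3$. We neither use nor prove that the
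Weil-Petersson volume itself has finite degree.

\section{Conical metrics of angle $4\pi$}

Fix $g\geq2$, and write $\cT=\cT_{g,1}$ and $\cM=\cM_{g,1}$. The group
$G=PSL_2(\R)$ acts on the upper half plane $\HH$. Every $(X,p)\in\cT$
carries a unique conformal metric of curvature $-1$ whose only singularity
is a cone point of angle $4\pi$ at $p$. Its area is $2\pi(2g-3)$. It is
induced by a holomorphic developing map $f:\wt X\to\HH$, equivariant under
the holonomy $\rho:\Pi=\pi_1(X,p)\to G$. For a lift $\wt p$ of $p$ we put
$s=f(\wt p)$, and we choose a coordinate $z$ at $\wt p$ with
\[
f=s+z^2 .
\]
The Euler number of $\rho$ is $2g-3$, for a suitable sign convention. Since
it is not zero, $\rho$ is non-elementary, and its image is either dense or
a cocompact lattice. The conjugacy classes of representations with this
Euler number form a symplectic manifold $\cR$ of dimension $6g-6$
\cite{Go1}. The following fact is well known, cf.\ \cite{Tan,FR}.

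\begin{lemma}
The map $X\mapsto(\rho,s)$ is a local homeomorphism from $\cT$ to
$(\Hom(\Pi,G)\times\HH)/G$. The fibers of $\cT\to\cR$ are holomorphic
curves with local coordinate $s$.
\end{lemma}

\begin{proof}
Take a geodesic triangulation with the single vertex $p$. Its triangles are
determined by $(\rho,s)$, and they persist under small changes of this
pair. This gives a continuous injective local inverse, which is open by
invariance of domain. For fixed $\rho$ the deformation replaces a small
disk $z^2=f-s$ by the disk $z^2=f-s'$, which depends holomorphically on
$s'$.
\end{proof}

\begin{definition}
The form $\omega_{WP}$ is the pull-back of the symplectic form of $\cR$.
The \emph{leaves} are the connected components of the fibers of
$\cT\to\cR$, and also their images in $\cM$. An \emph{invariant measure} is
a family of Radon measures on the local transversals in $\cT$ which is
preserved by sliding along leaves and by the mapping class group. The
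invariant measure given by $\omega_{WP}^{3g-3}$ is denoted by $\nu_{WP}$.
\end{definition}

Two geodesic segments of equal length which issue from $p$ at an angle of
$2\pi$ are called \emph{twins}. They have the same image under $f$. Suppose
that they are embedded and meet only at $p$. Cutting along them and
regluing crosswise moves $s$ along this image, within the leaf.

\begin{remark}\label{re:inj}
Injective representations are dense in $\Hom(\Pi,G)$ by \cite{DK}. Hence
each equation $\rho(\gamma)=1$ with $\gamma\neq1$ defines a nowhere dense
analytic subset of $\cR$, and $\nu_{WP}$-almost every leaf has injective
holonomy.

If $\rho(\Pi)$ is discrete, then $f$ induces a covering of the compact
orbifold $\HH/\rho(\Pi)$ with one simple branch point. The leaf is obtained
by moving the branch value. It is an algebraic curve, called a
\emph{Hurwitz curve}.
\end{remark}

On the family $X_s$ over a leaf we denote by $\pt_s$ the derivative at
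constant $f$. It is a $\Pi$-invariant vector field, holomorphic away from
the cone points, and
\begin{equation}\label{eq:ds}
\pt_s\big(c(s)z^j\big)=c'(s)z^j-\tfrac j2\,c(s)z^{j-2}.
\end{equation}

\begin{lemma}\label{le:desc}
Let $\varphi$ be a holomorphic family of functions on $\wt X_s$, with at
most simple poles at the cone points. If $\pt_s\varphi=0$, then
$\varphi=h\circ f$ for a holomorphic function $h$ on $\HH$.
\end{lemma}

\begin{proof}
By \eqref{eq:ds} the expansion of $\varphi$ at a cone point has no lowest
odd term. So $\varphi$ is locally a holomorphic function of $f$ everywhere.
The metric on $\wt X$ is complete, hence every polygonal path in $\HH$ can
be lifted. The monodromy theorem applies.
\end{proof}

\section{Period matrices along the leaves}

Tangent vectors to the Siegel space $\mathfrak H_g$ are symmetric matrices,
and their rank is invariant under $Sp_{2g}(\R)$. By Rauch's formula, the
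derivative of the period matrix along a leaf is a non-zero multiple of
$(\omega_i(p)\omega_j(p))$, where the $\omega_i$ are the normalized abelian
differentials. It has rank one, because the canonical system has no base
points.

The squared Hodge norm of $\chi=(a,b)\in\R^{2g}$ is
\[
N_\chi(\tau)={}^t\ol{(a+\tau b)}\,(\operatorname{Im}\tau)^{-1}(a+\tau b).
\]
For a suitable normalization of the invariant metric, every unit vector $v$
of rank one satisfies
\begin{equation}\label{eq:N}
\pt\ol\pt N_\chi(v,\ol v)=|\pt N_\chi(v)|.
\end{equation}
Indeed, by invariance we may assume that $\tau=\sqrt{-1}\,I$ and that only
$\tau_{11}$ varies. This reduces the claim to $g=1$ and
$N_\chi=1/\operatorname{Im}\tau$, where it is immediate.

\begin{definition}
A non-empty closed set $F\subset\mathfrak H_g$ \emph{satisfies the maximum
principle} if no smooth function has a local maximum on $F$ at a point
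where its Levi form is positive on all vectors of rank one.
\end{definition}

Subtracting $|\tau-\tau_0|^4$ shows that it suffices to test strict local
maxima $\tau_0$. A single point does not satisfy the maximum principle.

\begin{lemma}\label{le:min}
Suppose that $F$ satisfies the maximum principle, and that $N_\chi$ attains
its minimum $\mu$ on $F$. Then so does $F'=F\cap\{N_\chi=\mu\}$ satisfy the
maximum principle.
\end{lemma}

\begin{proof}
Let $\phi$ have a strict local maximum on $F'$ at $\tau_0$, and let its
Levi form exceed $c>0$ on unit vectors of rank one near $\tau_0$. Choose a
small closed ball $B$ around $\tau_0$ on which the oscillation of $\phi$ is
less than $c$. Put $\psi=\exp(-(N_\chi-\mu)/\eps)$. At points of $F$,
equation \eqref{eq:N} gives
\[
\pt\ol\pt\psi(v,\ol v)
=\psi\cdot\big(\eps^{-2}|\pt N_\chi(v)|^2-\eps^{-1}|\pt N_\chi(v)|\big)
\geq-\tfrac14 .
\]
So the Levi form of $\phi+c\psi$ is positive on vectors of rank one at all
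points of $F\cap B$. As $\eps\to0$, the maxima of this function on
$F\cap B$ converge to $\tau_0$. This is a contradiction.
\end{proof}

\begin{proposition}\label{pr:short}
Every leaf contains surfaces with arbitrarily short non-separating simple
closed curves.
\end{proposition}

\begin{proof}
Let $L\subset\cM$ be a leaf, and let $F$ be the closure of the set of all
period matrices of surfaces in $L$. We first show that $F$ satisfies the
maximum principle. Let $D\subset\mathfrak H_g$ be the analytic set of
products of principally polarized abelian varieties. The period map of
$\cM$ is proper over the complement of $D$. So a point of $F\setminus D$
comes from a point of $\ol L$, and lies on a holomorphic disk in $F$ with
tangent of rank one. Hence the maximum principle holds there.

Suppose that it fails for $\phi$, with a strict maximum at $\tau_0\in D$.
Let $h_i$ be local equations of $D$. Since $F\setminus D$ is dense in $F$,
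the function $\phi+\eps\log\sum|h_i|^2$ has a local maximum on
$F\setminus D$ near $\tau_0$ for small $\eps>0$. The added term is
plurisubharmonic, so this has just been excluded.

Assume now that $F$ is compact modulo $Sp_{2g}(\Z)$. Then we can choose
$\tau\in F$ and independent $\chi_1,\dots,\chi_{2g}\in\Z^{2g}$ for which
$(N_{\chi_1}(\tau),\dots,N_{\chi_{2g}}(\tau))$ is lexicographically
minimal. We apply Lemma~\ref{le:min} successively to these classes. The
resulting set is compact, since the norms of a basis are bounded on it. So
we may continue with all the classes $\chi_i+\chi_j$. On the last set the
Hodge norm is constant. It is therefore a point, a contradiction.

Thus a sequence in $L$ converges to a stable curve which is not of compact
type. These surfaces contain non-separating annuli whose moduli tend to
infinity. As the area is constant, the annuli contain core curves whose
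lengths tend to zero.
\end{proof}

\section{Short loops and bigons}

\begin{definition}
A \emph{bigon} is a simple closed curve formed by two twins with a common
endpoint $q\neq p$.
\end{definition}

If the angles of a bigon at $q$ are $\theta$ and $2\pi-\theta$, its
holonomy is a rotation by $\pm\theta$. Bigons persist under small
deformations in $\cT$: one aims both twins at the new fixed point.

\begin{theorem}\label{th:bigon}
Every leaf with injective holonomy contains a surface with a non-separating
bigon.
\end{theorem}

The proof occupies this section. We fix such a leaf $L\subset\cT$. A
\emph{loop} is a geodesic segment from $p$ to $p$ which does not meet $p$
in between. We use the same letter for a loop, its class in $\Pi$ and its
holonomy. So the length of $\gamma$ is $|\gamma|=d(s,\gamma s)$.

Let $\eta(X)$ be the least number $r$ such that the loops of length at most
$r$ generate a non-cyclic group. Let $m(X)$ be the least length of a closed
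curve which is non-zero in $H_1(X,\Z/2)$. A minimizer, called a
\emph{systole}, is a non-separating simple closed geodesic. We call $X$
\emph{taut} if some systole passes through $p$. A closed geodesic which
misses $p$ persists, with constant length, under small moves in the leaf.
This has the following consequence.

\begin{remark}\label{re:taut}
Along a path in $L$, the first surface on which $m$ takes a given value
below its initial value is taut.
\end{remark}

\begin{lemma}\label{le:ball}
There is $\eps_0>0$ with the following properties.
\begin{itemize}
\item[(i)] The ball of radius $\eps_0$ around $p$, together with the disks
in its complement, has Euler characteristic at least $-1$.
\item[(ii)] On each component $U$ of $L\cap\{\eta<\eps_0\}$ the function
$\eta$ has a positive lower bound.
\end{itemize}
\end{lemma}

\begin{proof}
Let $l(r)\leq4\pi\sinh r$ be the length of the boundary of the ball $B_r$.
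The Gauss-Bonnet inequality for parallel curves \cite{Har} reads
\[
l'(r)\leq2\pi\chi(B_r)+2\pi+\operatorname{Area}(B_r)
\]
in the sense of distributions. If (i) fails, then $\chi(B_r)\leq-2$ for all
$r\geq\eps_0$. For small $\eps_0$ this forces $X=B_{6\eps_0}$, whose area
is too small.

On $U$, a shortest loop and a shortest loop which is not a power of it are
simple and meet only at $p$. Their regular neighborhood $W'$ is a pair of
pants or a one-holed torus. If two boundary curves of $W'$ bound an
annulus, let $W$ be the union of $W'$ with this annulus. Otherwise let
$W=W'$. By (i) the isotopy class of $W$ in the closed surface is locally
constant, hence constant on $U$. So the trace of the commutator of a basis
of $\pi_1(W)$ is constant on $U$. It differs from $2$, because $\rho$ is
injective.

If $\eta\to0$ in $U$, then along a subsequence the two loops converge, as
seen from $s$, to rotations about $s$. If $W=W'$, the above trace tends to
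$2$. If $W\neq W'$, the commutator is the product of two short closed
paths, one conjugate to the inverse of the other. Again the trace tends to
$2$. This proves (ii).
\end{proof}

We write Killing fields of $\HH$ as real quadratic polynomials $\xi(w)$.
Each $w=x+iy\in\HH$ defines a Euclidean norm $\|\xi\|_w$, equivariantly
under $G$. It is comparable to $|\xi(w)|/y+|\xi'(w)|+y|\xi''|$, and it is
convex along geodesics. For $\gamma\in G$ close to the identity, as seen
from $s$, we write $\gamma=\exp\xi_\gamma$.

A \emph{figure eight} $(\alpha,\beta)$ consists of two simple loops which
meet only at $p$ and do not cross there. Cutting along it produces three
boundary circles. We orient the loops so that these are $\alpha$ and
$\beta$, with the surface on their right, and $\alpha\beta$, with the
surface on its left. The figure eight is \emph{$\eps$-thin} if
$\|\xi_\alpha\|_s,\|\xi_\beta\|_s\leq\eps$, and if the angles on the right
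of $\alpha$ and $\beta$ are close to $\pi$ rather than to $3\pi$. Its
\emph{opening} is the angle $\psi\in[0,\pi]$ between $\xi_\alpha(s)$ and
$\xi_\beta(s)$. The corners of the third circle are $\pi\pm\psi+O(\eps)$.

\begin{lemma}\label{le:eight}
For every $\delta>0$ there is $\eps>0$ with the following property. Let
$(\alpha,\beta)$ be an $\eps$-thin figure eight. Let $s$ move along a path
on which $\xi_\alpha,\xi_\beta$ have norms at most $\eps$, do not vanish,
and make an angle at most $\pi-\delta$. Then the path lifts to the leaf,
and $(\alpha,\beta)$ remains an $\eps$-thin figure eight. If two of the
three circles bound an annulus, this holds until they touch.
\end{lemma}

\begin{proof}
For $A=\alpha,\beta,\alpha\beta$ the corresponding circle develops to a
closed polygon in the cylinder $\HH/\langle A\rangle$. For elliptic $A$
this symbol means the cone whose angle is the small rotation angle of $A$.
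The polygon is determined by $s$. It remains embedded along the path: on
the scale of its length the cylinder is almost flat, and by the assumption
on the angle its one or two sides advance in a common direction.

Extend the cut surface by attaching to each circle the missing side of its
cylinder. A component which is not an annulus becomes a complete hyperbolic
surface with funnels, cusps or cone points of small angle. By the collar
lemma (see \cite{DP} for cone points), the regions
$\{w:d(w,Aw)<\eps_1\}/\langle A\rangle$ embed disjointly in it, for a
universal $\eps_1$. The moving polygons stay in these regions. Cut along
them and identify corresponding sides. The holonomy is unchanged, and the
total angle at the vertex remains $4\pi$ by continuity.
\end{proof}

\begin{proposition}\label{pr:isol}
There are $c>0$ and surfaces $X_n\in L$ with $\eta(X_n)\geq c$, which
contain non-separating simple closed geodesics through $p$ whose lengths
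tend to zero.
\end{proposition}

\begin{proof}
By Proposition~\ref{pr:short} and Remark~\ref{re:taut} there are taut
$X_n\in L$ with $m(X_n)\to0$. We may assume that $\eta\to0$ along every
such sequence. Let $U_n$ be the component of $L\cap\{\eta<\eps_0\}$ which
contains $X_n$, and let $m_n=\inf_{U_n}m$. Then $m_n>0$ by this assumption,
Remark~\ref{re:taut} and Lemma~\ref{le:ball}(ii).

\smallskip
\emph{Claim.} For large $n$, some surface in $U_n$ contains a figure eight
$(\gamma,\beta)$ of opening at most $3\pi/4$, such that $\gamma$ is
non-separating, $|\gamma|<3m_n/2$, and $s$ lies on the axis of $\gamma$. It
is $\eps_n$-thin, where $\eps_n\to0$.

\smallskip
Fix $n$. Choose a sequence of taut surfaces $X^k\in U_n$, with systoles
$\gamma$ through $p$, such that $|\gamma|\to m_n$. We call a quantity
\emph{definite} if it has a positive lower bound independent of $k$.

Suppose first that the injectivity radius at $p$ is definite. Then $s$ can
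be moved by a definite distance within $U_n$. The loop $\gamma$ persists
under any such move which does not lengthen it. Otherwise it would break
into loops shorter by a definite amount, one of them non-zero in
$H_1(X,\Z/2)$. Moving $s$ toward the axis or the fixed point of $\gamma$
shortens $\gamma$ by a definite amount, unless $\gamma$ is hyperbolic and
the distance from $s$ to its axis tends to zero. So the latter holds, and
for large $k$ we move $s$ onto the axis. Now $\gamma$ has angles $\pi$ on
its right and $3\pi$ on its left.

Cut along $\gamma$. Let $\beta$ be a shortest closed path in the cut
surface, based at the corner of angle $3\pi$, which is not a power of
$\gamma$. It is a simple loop, and $(\gamma,\beta)$ is a figure eight. It
is short for large $n$. For otherwise the two sides of $\gamma$ would have
disjoint annular neighborhoods of a width bounded below independently of
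$n$, whereas $\eta$ is small.

The total exterior angles of the circles $\beta$ and $\gamma\beta$ are
opposite, say $\pm\vartheta$. We show that $\vartheta$ is small for large
$n$. For one of the two circles the lengths of the parallel curves decrease
at a rate of about $|\vartheta|$. So the adjacent annulus ends within a
distance $O((|\gamma|+|\beta|)/|\vartheta|)$. If $\vartheta$ is not small,
Lemma~\ref{le:ball}(i) shows that the adjacent component is itself an
annulus. Its other boundary is the smooth circle $\gamma$, because $\gamma$
is non-separating. By Gauss-Bonnet $|\vartheta|$ is then the area of this
annulus, which is at most its perimeter. Thus the figure eight is thin.

If the opening exceeded $3\pi/4$, the third circle would have a corner of
angle at most $\pi/4+O(\eps_n)$. Sweep out the triangle spanned at this
corner, starting from the longer side, until a copy of $p$ is met. This
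writes the longer of $\gamma,\beta$ as a product of two loops in the cut
surface. If $|\beta|>|\gamma|$, both are shorter than $\beta$, which
contradicts the choice of $\beta$. Otherwise both have length at least
$|\beta|$. Since their common vertex lies in the triangle, both are then
shorter than $\gamma$ by a definite amount. This contradicts
$|\gamma|\to m_n$.

Suppose next that the length of a shortest loop $\beta$ tends to zero as
$k\to\infty$. Then $\beta$ is separating, and it is much shorter than all
loops which are not its powers. So near $p$ its two sides converge to cones
whose angles add up to $2\pi$, one of the angles possibly being zero. The
systole stays on one side. A shortest curve cannot pass through a cone
point of angle less than $2\pi$. Hence this side has angle $2\pi$, and
$\gamma$ is straight in the limit. So $s$ approaches the axis of $\gamma$,
and $(\gamma,\beta)$ is a thin figure eight. Its opening is at most
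$2\pi/3$, for otherwise $\gamma\beta$ could be made shorter than $\gamma$.
The element $\beta$ tends to the identity. As a boundary curve of the
surface $W$ of Lemma~\ref{le:ball}, it lies in finitely many conjugacy
classes, so it is parabolic. Lemma~\ref{le:eight} now moves $s$ onto the
axis with a small change of the opening. The exception in that lemma is
excluded as in the last paragraph below. This proves the claim.

\smallskip
Choose the coordinate so that $\xi_\gamma=\ell w$, and let
$\xi_\beta=a_2w^2+a_1w+a_0$. By injectivity $\gamma$ and $\beta$ have no
common fixed point, so $a_0a_2\neq0$. On the axis
\[
\xi_\beta(iy)/\xi_\gamma(iy)=\big(a_1+i(a_2y-a_0/y)\big)/\ell .
\]
We move $s$ along the axis in a direction in which $|a_2y-a_0/y|$ increases
to infinity. The opening then moves toward $\pi/2$. Let $\eps\ll\eps_0$ be
given by Lemma~\ref{le:eight} for $\delta=\pi/4$, and stop when
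$\|\xi_\beta\|_s=\eps$. The numbers $a_1$ and $a_0a_2$ tend to zero as
$n\to\infty$, so $|\beta|$ is now comparable to $\eps$, whereas $|\gamma|$
has not changed. A neighborhood of $p$ is covered by the three annuli of
Lemma~\ref{le:eight}, and two of them have circumference comparable to
$\eps$ there. Hence $\eta\geq c$, with $c$ independent of $n$.

It remains to exclude the collapse of an annulus during this move. One of
its circles would be $\gamma$. Just before the collapse, a vertex of the
other circle would be very close to $\gamma$. Crossing the gap and
following $\gamma$ to $p$ gives a closed curve of length at most
$|\gamma|/2+o(1)<m_n$ which crosses the annulus once. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:bigon}]
Take the surfaces $X_n$ and the geodesics $\gamma$ of
Proposition~\ref{pr:isol}. We pass to subsequences freely. Orient $\gamma$
so that its angles are $\pi+\vartheta$ on the right and $3\pi-\vartheta$ on
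the left, with $0\leq\vartheta\leq\pi$. Both sides have annular
neighborhoods of width $c/3$.

Suppose that $\gamma$ is elliptic, with fixed point within $c/4$ of $s$.
Then the isosceles triangle with base $\gamma$ and this apex embeds on the
left of $\gamma$, and its legs form a bigon homotopic to $\gamma$. So we
may exclude this case. Then $\vartheta=O(|\gamma|)$, and
$\xi_\gamma/|\gamma|$ converges, as seen from $s$.

Seen from $p$, the left side of $\gamma$ converges to a complete hyperbolic
surface $Y$ of finite area, on which $p$ is a regular point. It has a cusp,
because $\gamma$ is non-separating. On the right of $\gamma$ there is an
expanding annulus $K$. By the Margulis lemma and $\eta\geq c$, it is
embedded until its circumference reaches a fixed positive number. Seen from
there, the surfaces converge to a complete surface $Y'$ of finite area, in
which $K$ becomes a cusp. Either the two base points remain at bounded
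distance, and then $Y'=Y$, or their distance tends to infinity.

\smallskip
\emph{Step 1: moving $p$ into a cusp.} Choose a cusp of $Y$; if $Y'=Y$,
take the one given by $K$. A ray from $p$ into $K$ has its twin in $Y$.
Since the parabolic points of each cusp are dense, we can choose the ray so
that in the limit its twin runs into the given cusp. Normalize so that
$s=i$, and so that both rays develop downward along the imaginary axis.
Then, uniformly for bounded $w$,
\begin{equation}\label{eq:t}
\xi_\gamma(w)=t\,(1+O(|w|)),\qquad 0<t\to0 .
\end{equation}
Fix a small $y_0$, and move $s$ to $iy_0$ by a bounded number of surgeries
along short twins. Each surgery removes a strip of width $O(t)$ from $K$
and inserts it along the other twin. So $Y$ and $Y'$ are unchanged, and $p$
now lies deep in the cusp. Let $\alpha$ be the loop around the cusp, with
the cusp on its right. Then $(\gamma,\alpha)$ is an $O(y_0)$-thin figure
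eight, and $\xi_\alpha\to-\kappa w^2$ for some $\kappa>0$.

\smallskip
\emph{Step 2: the case $Y'=Y$.} Here $\gamma$ and $\alpha$ bound an annulus
in $K$. There is $D\in\Pi$ which maps the lift of this annulus adjacent to
$\alpha$ to the lift adjacent to $\gamma$, so that
$D\alpha D^{-1}=\gamma^{-1}$. Comparing the two Killing fields, we get
\[
D(w)=w_1-\frac{t\,(1+o(1))}{\kappa\,(w-w_0)},\qquad w_0,w_1\to0 .
\]
Multiplying $D$ on the left by a power of $\gamma$, we achieve
$w_1=w_0+O(t)$. Then $\tr D\to0$, and $D$ fixes a point
$q=w_0+i\sqrt{t/\kappa}\,(1+o(1))$. The twins which develop to $[s,q]$
enter the annulus from opposite ends. They cross its parallel circles
monotonically, and they end at the same point. So they form a bigon. It
crosses the annulus once and is therefore non-separating.

\smallskip
\emph{Step 3: the other case.} We shall send both twins through $K$ into
$Y'$. Choose a simple geodesic of $Y'$ from the cusp $K$ to itself. Its two
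ends divide the horocycles in a ratio $\lambda:(1-\lambda)$, with
$0<\lambda<1$. Fix $\delta>0$ much smaller than $\lambda$ and $1-\lambda$.

By a diagonal argument we let $y_0$ tend to zero slowly. The annulus on the
right of $\alpha$ contains a closed geodesic, so $\alpha$ is hyperbolic.
After a small translation of the coordinate, and with $\kappa$ now
depending on $n$, we have $\xi_\alpha=-\kappa(w^2-b^2)$, where $b$ is real
and tends to zero. Put
\[
v=\sqrt{b^2+\lambda t/\kappa},\qquad y_1=\frac{\delta t}{2\kappa v}.
\]
We may assume $v=o(y_0)$. Move $s$ to $v+iy_0$, and then down to
$s_1=v+iy_1$. On the vertical segment
\begin{equation}\label{eq:ratio}
-\frac{\xi_\alpha}{\xi_\gamma}(v+iy)
=(1+o(1))\Big(\lambda+\frac\kappa t\,(2ivy-y^2)\Big).
\end{equation}
The last factor has real part less than $1$ and imaginary part at least
$\delta$. So the opening stays below $\pi-\delta/2$. The norms of both
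Killing fields are $O(v/\delta)+o(1)$ at $s_1$, and by convexity they tend
to zero uniformly on the segment. No two of the three circles bound an
annulus. So Lemma~\ref{le:eight} applies.

By \eqref{eq:ratio},
$\alpha^{-1}s_1=s_1+t(\lambda+i\delta+O(\delta^2)+o(1))$, where the term
$O(\delta^2)$ is real. Thus the vertex $\alpha^{-1}\wt p$ of the third
circle lies just above the interior of the segment from $\wt p$ to
$\gamma\wt p$. An almost vertical ray from this vertex crosses $\gamma$
into $K$. Its twin enters $K$ directly at $\wt p$.

In the coordinate $u=(w-v)/t$ the point $s_1$ tends to $i\infty$, and the
maps $\gamma$ and $\alpha^{-1}$ tend to $u+1$ and $u+\lambda$. The ends of
the chosen geodesic of $Y'$ lift to vertical lines
$\operatorname{Re}u=u_1$ and $\operatorname{Re}u=u_1+\lambda$. There are
elements $B\in\Pi$ which converge to the deck transformation of $Y'$ taking
the second line to the first. This transformation reverses the direction.
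So $B\alpha^{-1}$ converges to a half turn about a point of the first line.
Let $q$ be the fixed point of $B\alpha^{-1}$.

The segments from $\wt p$ and $\alpha^{-1}\wt p$ which develop to $[s_1,q]$
and $\alpha^{-1}[s_1,q]$ project to twins. Their endpoints are identified
by $B$. In $K$ they are almost vertical, and their horizontal distance is
$\lambda+O(\delta)$ times the circumference. On compact parts of $Y'$ they
converge to the two halves of a simple geodesic. So they form a bigon. Its
class in $H_1(X,\Z/2)$ is $B+\alpha$.

Exchanging the two ends of the geodesic replaces $\lambda$ by $1-\lambda$,
and the class of $B$ by that of $B^{-1}\gamma^{-1}$. The classes of the two
bigons obtained in this way differ by $\gamma\neq0$. One of them is
non-separating.
\end{proof}

\section{Ergodicity of the Weil-Petersson foliation}

Let $\cN$ be the moduli space of the following data: a hyperbolic surface
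of genus $g-1$ with two cone points $q_+,q_-$ of angles $\theta$ and
$2\pi-\theta$, where $0<\theta<2\pi$, and directions $v_\pm$ at $q_\pm$. By
\cite{McO,Tr} it is a torus bundle, in the orbifold sense, over
$\cM_{g-1,2}\times(0,2\pi)$. In particular it is connected.

Cut along segments of equal small length $r$ in the directions $v_\pm$, and
reglue crosswise. The points $q_\pm$ merge into a regular point, the tips
merge into a cone point of angle $4\pi$, and the seams form a
non-separating bigon $\gamma$. This construction can be reversed for every
non-separating bigon. Since bigons persist, it is a local homeomorphism
from the space of the data and $r$ to $\cM$.

The leaves are given by changing $r$ and by rotating both directions
through the same angle. Rotating $v_+$ alone is the \emph{twist flow} along
$\gamma$. On the transversals it is the Hamiltonian flow of a constant
multiple of $\theta$ \cite{Go2}.

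In what follows $\nu$ is an invariant measure carried by leaves with
injective holonomy, and $Z$ is the closure of one such leaf.

\begin{lemma}\label{le:twist}
The pull-backs of $\nu$ and $Z$ to $\cN$ are invariant under the twist
flow.
\end{lemma}

\begin{proof}
If the holonomy is injective, $\theta/2\pi$ is irrational. The simultaneous
rotation is then a minimal and uniquely ergodic flow on the torus
$\R/\theta\Z\times\R/(2\pi-\theta)\Z$. So the product of $\nu$ with the
angular measure along this flow is invariant under the whole torus. The
pull-back of $Z$ is the closure of a union of such tori.
\end{proof}

We identify the transversal at $X\in\cT$ with an open subset of $\cR$. Let
$\mathfrak a(X)$ be the Lie algebra of germs of Hamiltonian vector fields
whose local flows preserve $\nu$, respectively $Z$. It depends only on the
leaf of $X$. We call $X$ \emph{regular} if $\mathfrak a(X)$ spans the
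tangent space of $\cR$. Near a regular point $\nu$ is a constant multiple
of $\nu_{WP}$, and $Z$ is either empty or everything.

\begin{proposition}\label{pr:reg}
Every surface with a non-separating bigon is regular.
\end{proposition}

\begin{proof}
By Lemma~\ref{le:twist} the twist flow carries the algebras
$\mathfrak a(X)$ into each other. So regularity does not depend on $v_\pm$.
Let $e$ be a simple geodesic arc from $q_+$ to $q_-$, and let $v_\pm$ point
along $e$. After regluing, the two halves of the rest of $e$ are twins.
They form a second bigon $\gamma_e$, with angle $\pi$, which crosses
$\gamma$ once. Taking a shortest arc, we see that it suffices to treat the
case $\theta=\pi$.

In this case the surface of genus $g-1$ is an orbifold $O$, and every
simple arc $e$ from $q_+$ to $q_-$ is isotopic to a simple geodesic. Let
$y_e$ be a local branch of $\tr\rho(\gamma_e)$. The twist flow multiplies
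$\rho(\gamma_e)$ by rotations about the fixed point of $\rho(\gamma)$.
Denoting its derivative by a dot, we have
\begin{equation}\label{eq:y}
\ddot y_e=-\tfrac14y_e,\qquad y_e^2+4\dot y_e^2=4\cosh^2(|e|/2).
\end{equation}
When $v_\pm$ point along $e$, the Hamiltonian field of $y_e$ belongs to
$\mathfrak a(X)$, by Lemma~\ref{le:twist} applied to $\gamma_e$. Its
bracket with the twist field is the field of $\dot y_e$. By \eqref{eq:y}
the span of these two fields is invariant under the twist flow. Hence it
lies in $\mathfrak a(X)$ for all $v_\pm$.

It remains to show that a tangent vector $\xi$ of $\cR$ which annihilates
$d\theta$ and all $dy_e,d\dot y_e$ is zero. Since $d\theta(\xi)=0$, it
induces a tangent vector $\xi'$ of the Teichm\"uller space of $O$. By
\eqref{eq:y} all the lengths $|e|$ are stationary along $\xi'$. Given a
simple closed geodesic of $O$, twist an arc which crosses it $j$ times
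around it. The length of this arc, divided by $j$, converges to a multiple
of the length of the geodesic, together with its derivatives \cite{Ke}. So
all simple closed geodesics have stationary length, and $\xi'=0$. Thus
$\xi$ is a multiple of the twist field. This field moves $(y_e,\dot y_e)$,
so $\xi=0$.
\end{proof}

\begin{theorem}\label{th:erg}
Let $g\geq2$.
\begin{itemize}
\item[(i)] Every leaf with injective holonomy is dense in $\cM_{g,1}$.
\item[(ii)] Every invariant measure carried by the leaves with injective
holonomy is a constant multiple of $\nu_{WP}$.
\item[(iii)] The foliation is ergodic: a measurable union of leaves is
null or has null complement.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\Omega\subset\cM$ be the union of the leaves which contain a
non-separating bigon. It is open, and it is connected because $\cN$ is. By
Theorem~\ref{th:bigon} it contains all leaves with injective holonomy. By
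Remark~\ref{re:inj} it has full measure and is dense. By
Proposition~\ref{pr:reg} all its points are regular. So $Z\cap\Omega$ is
open, closed and non-empty in $\Omega$, which gives (i). Likewise the
density of $\nu$ is constant on $\Omega$, which gives (ii). For (iii),
apply (ii) to the restriction of $\nu_{WP}$ to the given set.
\end{proof}

\section{Hodge theory of the normal bundle and invariant measures}

Let $\mathbb V$ be the flat bundle on $X$ associated with the adjoint
representation. Its sections are quadratic polynomials in $w$. Those
divisible by $(w-f)^j$ form a holomorphic subbundle $\cF^j$, and this
filtration defines a polarized real variation of Hodge structure of weight
two. By Deligne's theorem \cite[\S2]{Zu}, the space
$H=H^1(X,\mathbb V)=T_\rho\cR\otimes\C$ carries a real Hodge structure of
weight three. It is polarized by Goldman's form, and $F^jH$ is the first
hypercohomology of the complex
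\begin{equation}\label{eq:cx}
\cF^j\longrightarrow\cF^{j-1}\otimes\Omega^1_X .
\end{equation}
Along a leaf we obtain a variation of Hodge structure on the constant space
$H$. We write $\Phi:H^{j,3-j}\to H^{j-1,4-j}$ for its Higgs field,
evaluated on $\pt/\pt s$.

\begin{lemma}\label{le:vhs}
The space $H^{2,1}$ is a line, and $\Phi$ maps it isomorphically onto
$H^{1,2}$. If a non-zero constant real class is annihilated by $\Phi$ on an
open subset of a leaf, then $\rho(\Pi)$ is discrete.
\end{lemma}

\begin{proof}
For $j\geq1$ the map \eqref{eq:cx} is injective, so $F^jH$ is the space of
sections of its cokernel. A holomorphic $\mathbb V$-valued form reads
\[
\big(A(w-f)^2+B(w-f)+C\big)\,df,\qquad A,B,C=O(z^{-1}).
\]
Away from $p$ it is cohomologous to $\varphi\,(w-f)^2df$, where
$\varphi=A+\frac12B'+\frac12C''$ and the prime means $d/df$. It lies in the
image of $\cF^1$ exactly when $\varphi=0$. Hence $F^1H$ is the space of
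quadratic differentials $\varphi\,df^2$ which are holomorphic away from $p$
and satisfy
\[
\varphi=c_5z^{-5}+c_3z^{-3}+O(z^{-1}).
\]
The subspace $F^2H$ is given by $c_5=0$, and $F^3H$ by $c_5=c_3=0$. Since
$H^1(X,K_X^2(-p))=0$, the two coefficients can be prescribed freely. The
flat connection is $\varphi\mapsto\pt_s\varphi$, and
$\pt_sz^{-3}=\frac32z^{-5}$. This proves the first assertion.

A real class annihilated by $\Phi$ therefore lies in
$H^{3,0}\oplus H^{0,3}$. If it is constant, so is its $(3,0)$-part
$\varphi\,df^2$. Thus $\pt_s\varphi=0$. By Lemma~\ref{le:desc} we have
$\varphi=h\circ f$, and $h\,dw^2$ is a non-zero holomorphic quadratic
differential on $\HH$ which is invariant under $\rho(\Pi)$. So this group
is not dense.
\end{proof}

\begin{lemma}\label{le:sub}
Let $\xi\neq0$ be a flat section of a polarized variation of Hodge
structure over a disk, and let $u=\log\|\xi\|^2$. Then
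$\pt\ol\pt u\geq c\,|\pt u|^2$, where $c>0$ depends only on the Hodge
numbers. If $u$ is constant, then $\Phi\xi=\Phi^*\xi=0$.
\end{lemma}

\begin{proof}
For $N=\|\xi\|^2$, flatness gives the standard formulas
\[
\pt N=-2\langle\Phi\xi,\xi\rangle,\qquad
\pt\ol\pt N=2\|\Phi\xi\|^2+2\|\Phi^*\xi\|^2 .
\]
They imply the last assertion. Let $\xi^j$ be the Hodge components, and put
$t_j=\frac12-\eps j$ with $\eps>0$ small. We have
\[
|\langle\Phi\xi^j,\xi^{j-1}\rangle|\leq
t_j\|\Phi\xi^j\|\,\|\xi^{j-1}\|+(1-t_j)\|\xi^j\|\,\|\Phi^*\xi^{j-1}\|,
\]
and $t_{j+1}^2+(1-t_j)^2\leq(1-\eps)/2$. The Cauchy-Schwarz inequality
gives $|\pt N|^2\leq(1-\eps)N\,\pt\ol\pt N$, as required.
\end{proof}

We replace $\cM$ by a finite cover which is a quasi-projective manifold,
and fix a projective embedding with Fubini-Study form $\omega$. An
invariant measure $\nu$ defines a closed positive current $T$ of
bidimension $(1,1)$, by integrating first over the leaves and then with
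respect to $\nu$. Its \emph{degree} is $\int T\wedge\omega$.

\begin{proposition}\label{pr:irr}
Let $\nu$ have finite degree. Let $0\neq E\subsetneq T_\rho\cR$ be a Borel
family of subspaces, defined $\nu$-almost everywhere, which is constant
along leaves and invariant under the mapping class group. Then
$\nu$-almost every leaf has discrete holonomy.
\end{proposition}

\begin{proof}
Equations for the boundary of $\cM$ give a proper smooth function
$\phi:\cM\to(-\infty,0]$ with $dd^c\phi\geq-C\omega$. Let $h$ be convex and
zero on $(-\infty,-2j]$, with $h''=1/j$ on $[-2j,-j]$ and $h''=0$
elsewhere. The identity $\int T\wedge dd^ch(\phi)=0$ shows that
\[
\int_{-2j\leq\phi\leq-j}T\wedge d\phi\wedge d^c\phi=O(j).
\]
So the compactly supported functions $\chi_j=h'(\phi)$ tend to $1$, and
$\int T\wedge d\chi_j\wedge d^c\chi_j\to0$.

Apply Lemma~\ref{le:sub} to a flat generator $\xi$ of
$\det E\subset\bigwedge H$. On each leaf $u$ is defined up to a constant,
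so its leafwise differential is well defined. Integration by parts along
the leaves gives
\[
c\int\chi_j^2\,T\wedge du\wedge d^cu
\leq\int\chi_j^2\,T\wedge dd^cu
=-2\int\chi_j\,T\wedge d\chi_j\wedge d^cu .
\]
By the Cauchy-Schwarz inequality the left-hand side tends to zero. So $u$
is constant on almost every leaf. There $\Phi$ and $\Phi^*$ annihilate
$\det E$, and hence preserve $E_\C$.

Let $H'$ be the sum of $\Phi^*H^{2,1}$, $H^{2,1}$, $H^{1,2}$ and
$\Phi H^{1,2}$. By Lemma~\ref{le:vhs}, $\Phi$ acts on $H'$ as a single
Jordan block. So $H'$ is irreducible under the pair $\Phi,\Phi^*$. Both
operators vanish on its orthogonal complement $H''$, which is also its
symplectic complement. Therefore $E_\C\subset H''$ or $E_\C\supset H'$. In
the second case the symplectic complement of $E$ lies in $H''$. One of the
two cases holds on an open subset of the leaf, and Lemma~\ref{le:vhs}
concludes the proof.
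\end{proof}

\begin{theorem}\label{th:meas}
Let $g\geq2$. Every invariant measure of finite degree is the sum of a
constant multiple of $\nu_{WP}$ and a measure carried by algebraic leaves.
\end{theorem}

\begin{proof}
By Theorem~\ref{th:erg} we may assume that $\nu$ is carried by leaves with
non-injective holonomy. For such a $\rho$, let $V$ be the smallest closed
subvariety of $\Hom(\Pi,PGL_2)$ which is defined over $\Q$, is invariant
under conjugation, and contains $\rho$. By minimality $\rho$ is a smooth
point of $V$. Let $E$ be the image of its real tangent space in
$T_\rho\cR$. There are only countably many such varieties, so $E$ is a
Borel family. It is invariant, and $E\neq T_\rho\cR$ by
Remark~\ref{re:inj}.

Almost all leaves with $E\neq0$ are Hurwitz curves, by
Proposition~\ref{pr:irr}. There are only countably many leaves with $E=0$.
One of positive measure is closed in $\cM$, since $\nu$ is locally finite,
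and it has finite area with respect to $\omega$. By the theorems of Bishop
\cite{Bi} and Chow it is algebraic.
\end{proof}

\section{Algebraic leaves}

We use the following theorem of Corlette and Simpson \cite{CS}, in the form
completed by Loray, Pereira and Touzet \cite{LPT}. A Zariski dense
representation of the fundamental group of a quasi-projective manifold into
$SL_2(\C)$ either factors projectively through an algebraic map to an
orbicurve, or is pulled back from a polydisk Shimura variety. In the second
case its traces are integers of a number field. Moreover each Galois
conjugate is then either unitary, or is real and admits an equivariant
holomorphic map from the universal cover to $\HH$.

\begin{lemma}\label{le:two}
Let $g\geq4$, and let $\rho(\Pi)$ be dense. Suppose that over an open
subset of the leaf there is a holomorphic family of non-constant maps
$f_2:\wt X_s\to\HH$, equivariant under a fixed representation $\rho_2$.
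Then $\rho_2$ is conjugate to $\rho$.
\end{lemma}

\begin{proof}
If $\pt_sf_2=0$, then $f_2=h\circ f$ by Lemma~\ref{le:desc}. The pull-back
of the hyperbolic metric under $h$ is invariant under $\rho(\Pi)$, hence
under $G$, and it has curvature $-1$. So $h$ is an isometry, which
conjugates the two representations.

Otherwise, for general $s$, the derivative $\pt_sf_2$ is a non-zero section
of $f_2^*T\HH$ over $X_s$, with at most a simple pole at $p$. This line
bundle has negative degree. So the section has a pole at $p$ and no zeros.
We show that this is impossible.

The Schwarzian derivative $R=\{f_2,s\}$, taken at constant $f$, is a
meromorphic function on $X_s$ with no pole other than $p$. At constant $f$
we have $s=f-z^2$, and $\pt f_2/\pt z\neq0$ at $z=0$. The chain rule gives
\[
R=\tfrac38z^{-4}+\frac{\{f_2,z\}}{4z^2}=\tfrac38z^{-4}+O(z^{-2}).
\]
By \eqref{eq:ds}, $\pt_s$ raises the order of a pole by two. So all even
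numbers from $4$ on are pole orders of functions holomorphic on
$X_s\setminus\{p\}$.

Suppose that $R$ is even in $z$. The functions $R$ and $\pt_sR$, with poles
of orders $4$ and $6$, then define a map of degree two which is ramified at
$p$.

Otherwise let $rz^j$ be the lowest odd term of $R$, where $j\geq-1$. The
function $\pt_s^2R-16R^2$ has a pole of order at most $6$. Its lowest odd
term is
\[
\big(\tfrac14j(j-2)-12\big)\,r\,z^{j-4}\neq0 .
\]
Subtracting multiples of $\pt_sR$ and $R$, we remove the terms $z^{-6}$ and
$z^{-4}$ without changing this one. We obtain a non-constant function whose
pole has order $1$, $2$, $3$ or $5$. If the order is odd, then all odd
numbers from $5$ on are pole orders too, and the Weierstrass gap theorem
gives $g\leq3$. So the order is two.

In both cases $X_s$ has an involution which fixes $p$. It preserves the
conical metric. The quotient has angle $2\pi$ at the image of $p$, and
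angle $\pi$ at the other branch points. So it is a hyperbolic orbifold, and
$\rho(\Pi)$ is discrete. This is a contradiction.
\end{proof}

\begin{theorem}\label{th:alg}
Let $g\geq4$. A leaf is algebraic if and only if it is a Hurwitz curve.
\end{theorem}

\begin{proof}
Let $L$ be algebraic, and assume that $\rho(\Pi)$ is dense. Let $\cX\to L$
be the universal family. Its monodromy preserves the conjugacy class of
$\rho$, and $\rho$ has trivial centralizer. So $\rho$ extends to
$\pi_1(\cX)$. Finitely generated linear groups are residually finite, so on
a finite Galois cover $\cX'$ this extension lifts to $SL_2(\R)$.

Suppose that it factors through a map $F:\cX'\to C$ to an orbicurve. We may
take $F$ surjective on fundamental groups. It is non-constant on the
fibers, so $C$ is compact. Let $h:\wt C\to\HH$ be the equivariant harmonic
map. By uniqueness of equivariant harmonic maps, $f=h\circ F$ on every
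fiber. Hence $h$ is holomorphic. A critical value of $h$ would be a
critical value of $f$ on every fiber, and so would belong to the orbit
$\rho(\Pi)s$ for all $s$ in an open set. Thus $h$ has no critical points.
Since $C$ is compact, $h$ is a covering of $\HH$, and $\rho(\Pi)$ is
discrete. This contradicts our assumption.

So we are in the second case of the theorem of Corlette and Simpson. Let
$\rho_2$ be a Galois conjugate which is not unitary. Its holomorphic map is
equivariant under all of $\Pi$, again by uniqueness. By Lemma~\ref{le:two},
$\rho_2$ is conjugate to $\rho$. Hence the numbers $\tr^2\rho(\gamma)$ are
integers of a fixed number field, and all their other conjugates lie in
$[0,4]$. Only finitely many such numbers lie in a bounded interval. This
contradicts the density of $\rho(\Pi)$.
\end{proof}

\end{document}
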